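\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\kk}{\Bbbk}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title{Metrics with Finite Heat Kernel Expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Riemannian metrics in dimensions two and three that
carry a Schr\"odinger operator with finitely many nonzero Hadamard
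coefficients: they are the flat metrics on surfaces and the metrics of
constant curvature on three-manifolds. The result is local, the
potential is arbitrary, and no bound is placed on the number of
coefficients. The same method shows that a spherically symmetric
space-time of any even dimension carries a Huygens operator $\Box_g+V$
only if it is conformally flat.
\end{abstract}
\maketitle

Let $(M,g)$ be a connected smooth pseudo-Riemannian manifold of
dimension $n$. An operator $\cL$ on $M$ is of \emph{Laplace type} if
$\cL+\Delta_g$ has order at most one, and is a \emph{Schr\"odinger
operator} if $\cL=-\Delta_g+V$. The lower order coefficients are smooth
and may be complex matrices. Near the diagonal $x=\xi$, the equation
$(\pa_t+\cL)\Phi=0$ has the formal fundamental solution
\begin{equation}\label{heat}
\Phi(x,\xi,t)=\frac{e^{-\gamma/4t}}{(4\pi t)^{n/2}}
\sum_{\nu=0}^\infty U_\nu(x,\xi)\,t^\nu ,
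\end{equation}
where $\gamma$ is the squared geodesic distance. The $U_\nu$ are the
\emph{Hadamard coefficients} of $\cL$. The first is
$U_0=\Theta^{-1/2}\Pi$, where $\Theta$ is the Jacobian of $\exp_\xi$
and $\Pi$ is parallel transport for the connection defined by the first
order terms; thus $\Pi=1$ for a Schr\"odinger operator. The quotients
$w_\nu=U_0^{-1}U_\nu$ are the smooth solutions of the transport
equations
\begin{equation}\label{tr}
(E+\nu)\,w_\nu=-U_0^{-1}\cL[\,U_0w_{\nu-1}],\qquad w_0=1,
\end{equation}
in which $E$ is the Euler field of normal coordinates centered at $\xi$.
We say that $\cL$ has a \emph{finite expansion} if some $U_\nu$, and
hence every later one, vanishes identically.

By Hadamard's criterion (\cite{H}; see \cite{Gu} for systems), an
operator on a Lorentzian manifold satisfies Huygens' principle exactly
when $n\ge4$ is even and $U_{n/2-1}$ vanishes on the cone $\gamma=0$.
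So for Riemannian $M$, the expansion of $\cL$ is finite if and only if
$\pa_t^2-\Delta_{\R^k}+\cL$ is a Huygens operator for some $k$.
Hadamard's problem of finding all such operators has two parts: to find
the metrics, and to find the lower order terms for each metric.

The second part has been studied mainly for the flat metric. Lagnese
\cite{L} settled it on the line (see also \cite{I}). The homogeneous
potentials on the plane were found in \cite{BL,B}, their Hadamard
coefficients were computed by Berest, Cramer and Eshmatov \cite{BCE},
and the rational case in any dimension was related to locus
configurations in \cite{CFV}. Curved examples come from symmetric
spaces with even root multiplicities \cite{CV}. Restrictions on the
metric have usually been obtained by expanding one fixed coefficient at
the diagonal. This gives strong results for special classes of
four-dimensional space-times, such as the static ones \cite{Il}, and
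partial results in dimension six \cite{S}; see \cite{Gu,BSW} for
surveys. But the calculation must be repeated for each $\nu$, and it
soon becomes unmanageable.

Our main result solves the first part in two and three variables, for
all $\nu$ at once.

\begin{theorem}\label{T1}
Let $(M,g)$ be a connected Riemannian manifold.

{\rm(a)} If $n=2$, then $M$ carries an operator of Laplace type with a
finite expansion if and only if $g$ is flat.

{\rm(b)} If $n=3$, then $M$ carries a Schr\"odinger operator with a
finite expansion if and only if $g$ has constant curvature.
\end{theorem}

Neither completeness nor analyticity is assumed. Part (a) shows that
nothing is lost in \cite{BL,B,BCE} by taking the principal part to be
Euclidean. We do not classify the lower order terms here.

\begin{remark}
The ``if'' statements are classical. On a three-manifold of constant
curvature $\kappa$, with distance $\vartheta$, we have
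$U_0=\vartheta/S_\kappa(\vartheta)$, where
$S_\kappa(\vartheta)=\sin(\sqrt\kappa\,\vartheta)/\sqrt\kappa$. This
function is killed by $-\Delta+\kappa$, so $U_1=0$ for that operator.
In dimension four not even local symmetry is forced. On the cone
$d\rho^2+\rho^2g_\kappa$ over such a three-manifold,
$U_0=\sin\vartheta/S_\kappa(\vartheta)$ is killed by
$-\Delta+(\kappa-1)\rho^{-2}$, while the scalar curvature is
$6(\kappa-1)\rho^{-2}$.
\end{remark}

On the way to part (a) we prove a result valid in all dimensions.

\begin{theorem}\label{T2}
Let $M=\Sigma\times N$ be a metric product with $\dim\Sigma=2$ and
$\dim N\ge1$. If some operator of Laplace type on $M$ satisfies
Huygens' principle, or has a finite expansion, then $\Sigma$ has
constant curvature.
\end{theorem}

The operator need not respect the product. An application to
spherically symmetric space-times is given at the end
(Theorem~\ref{T3}).

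The idea of the proofs is to look at the poles of $U_\nu$ at conjugate
points, where the leading terms can be computed for every $\nu$. A small
piece of a smooth manifold has no conjugate points, and there is no
analytic continuation with which to reach any. However, along a
geodesic, $w_\nu$ is a rational expression in functions of one endpoint
and functions of the other. It therefore lies in a localized tensor
product of two fields, and prime ideals of this tensor product serve as
conjugate points.

Several ingredients have precedents. The separation of the two endpoints
is visible in the formulas of \cite{I} and \cite{BCE}. Singularities of
potentials are used to study Hadamard's problem in \cite{B,BV,CFV}. The
tensor square of a differential field is a standard tool of
Picard--Vessiot theory \cite{PS}. The distinction between folding and
collapsing conjugate points goes back to Warner \cite{W}, and
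Lemma~\ref{fold} below is an algebraic form of the Airy asymptotics at a
fold \cite{Lu}. Theorem~\ref{T2} may be compared with Green's global
theorem on surfaces whose geodesics refocus \cite{Gr}.

\medskip

We begin by fixing notation; from now on $n\ge3$. Choose a point of $M$,
coordinates $y$ centered there, and an orthonormal frame
$X_1,\dots,X_n$, which is real if $g$ is Riemannian and complex
otherwise. Tangent vectors are written as columns in this frame,
$(\ ,\ )$ is the standard bilinear form, and $|v|^2=(v,v)$. All
coefficients are replaced by their Taylor series. Put $\cA=\C[[y]][u]$,
where $u$ is a tangent vector at $y$, and let $\mathsf T$ be the
geodesic spray acting on $\cA$. Let $(x,v)$ and $(\xi,v')$ be the
position and velocity, at times $s$ and $s'$, of the geodesic with
initial data $(y,u)$. They lie in $\cA[[s]]$ and $\cA[[s']]$. Put
\[
r=s-s',\qquad \tau=|u|^2,\qquad\text{so that}\quad\gamma=\tau r^2 .
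\]
We write $\pa_s$, or a dot, for the derivative at fixed $y,u,s'$. On
functions of $(x,\xi)$ we have $E=r\pa_s$. For a vector $\eta$, let
$\pa_\eta=\sum\eta_k\,\pa/\pa v'_k$, taken at fixed $\xi,s,s'$.

The Jacobi matrix $J$ is defined by $dx(\pa_\eta)=J\eta$, and
$\delta:=\det J=r^n\Theta$. By $\dot J$ we mean the covariant
derivative; $\dot J\eta$ is also the covariant derivative of $v$ along
$\pa_\eta$. The Gauss lemma, the Jacobi equation and the first variation
formula give
\begin{gather}
Jv'=rv,\qquad J^Tv=rv',\qquad J^T\dot J=\dot J^TJ,\label{gauss}\\
(v,dx)-(v',d\xi)=\tau\,dr+\tfrac12 r\,d\tau .\label{var}
\end{gather}
The field that fixes $x,s,s'$ and moves $v$ by $\eta$ moves $\xi$ by
$-J^T\eta$. Differentiation in $x$ at fixed $\xi,s,s'$ is given by
$X_i=\pa_{J^{-1}e_i}$. Finally, the fields
\[
\cE_0=\pa_s+\pa_{s'}-\mathsf T,\qquad \cE_1=\pa_{v'}-r\pa_s
\]
only reparametrize the geodesic. They kill $x$, $\xi$ and $rv$, and
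commute with the $X_i$. The first kills $r,\tau,\delta$, and the second
multiplies them by $-1$, $2$, $-n$ respectively.

Let $\kk$ be the fraction field of $\cA/(\tau)$. Using
$y,\,u_1+iu_2,\,u_3,\dots,u_n,\,\tau$ as coordinates, we embed $\cA$ in
$\kk[[\tau]]$. This amounts to working near a generic complex null
geodesic. Set
\[
F=\kk((s)),\qquad R=F\otimes_\kk F\subset\kk((s))((s')),\qquad
\cR=R[[\tau]] .
\]
Thus $R$ is the domain of finite sums $\sum f_i(s)g_i(s')$. A
\emph{vector field} will mean a linear combination of the $2n+2$
coordinate derivations. By the chain rule, the entries of $J$ and the
coefficients of $\pa/\pa v'_k$ lie in $\cR$. So do the entries of
$\Pi^{\pm1}$, since transport from $s'$ to $s$ factors through time $0$.

\begin{lemma}\label{sep}
The entries of $w_\nu$ lie in $\cR[1/r\delta]$. Moreover,
\begin{equation}\label{Z}
J=P_1(s)\,\bigl(Z(s)-Z(s')\bigr)\,P_2(s'),
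\end{equation}
where $P_1,P_2$ are invertible matrices over $\cA[[s]]$ and $Z$ is a
symmetric one.
\end{lemma}

\begin{proof}
Let $\phi(x,s,b)$ solve $\phi_s+|\nabla\phi|^2=0$ with
$\phi(x,0,b)=\sum b_kx^k$. Its characteristics are the geodesics with
$y=\pa\phi/\pa b$ and $u$ dual to $2b$. Hence $(x,s,b)$ and $(y,u,s)$
are equivalent coordinates on $\cA[[s]]$. Put $Z=\pa^2\phi/\pa b^2$.
Differentiating $\phi_b(x,s,b)=\phi_b(\xi,s',b)$ at fixed $\xi,s,s'$
gives \eqref{Z}.

In the variables $(x,s)$, the heat equation with $t=\hbar r$ reads
$\hbar^{-1}\Phi_s+\cL\Phi=0$. Integration along characteristics yields a
formal solution $e^{-\phi/\hbar}\alpha$, where
$\alpha=\sum\alpha_k\hbar^k$ has coefficients over $\cA[[s]]$ and
$\alpha_0$ is invertible. Given $\beta=\sum\beta_k(\xi,s',b)\hbar^k$,
expand
\[
\hbar^{-n}\int e^{-(\phi(x,s,b)-\phi(\xi,s',b))/\hbar}\,
\alpha\,\beta\;db
\]
by Laplace's formula at the critical point, which corresponds to the
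geodesic through $\xi$ and $x$. This is an algebraic operation on Taylor
series, and it commutes with differentiation in parameters. The result is
therefore a formal solution of the heat equation. Up to a constant, it
has the form
\begin{equation}\label{lap}
\hbar^{-n/2}\det\bigl(Z(s)-Z(s')\bigr)^{-1/2}
e^{-\gamma/4\hbar r}\sum_k I_k\hbar^k .
\end{equation}
Here $I_k-\alpha_0\beta_k$ is a polynomial in the entries of
$(Z(s)-Z(s'))^{-1}$ and in the $b$-derivatives of $\phi$, of the
$\alpha_i$, and of the $\beta_i$ with $i<k$. Each of these derivatives
has entries in $\cA[[s]]$ or $\cA[[s']]$, so $I_k$ has entries in
$\cR[1/\delta]$.

The series \eqref{heat} also has the form \eqref{lap}, with coefficients
$\Phi_k$ such that $\Phi_0^{-1}\Phi_k=r^kw_k$. Suppose $I_i=\Phi_i$ for
$i<k$. Then $\Phi_k-I_k$ solves the homogeneous transport equation, of
which $\alpha_0$ is a fundamental solution. So
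$\alpha_0^{-1}(\Phi_k-I_k)$ is a matrix over $\cA[[s,s']][1/r]$ killed
by $\pa_s$. Its entries lie in $\cA[[s']]$, and we can absorb it into
$\beta_k$. In this way we obtain $I_k=\Phi_k$ for all $k$, and
$r^kw_k=\beta_0^{-1}\alpha_0^{-1}I_k$.
\end{proof}

Let $\zeta\in F\setminus\kk$ and $\pi=\zeta(s)-\zeta(s')$. By a
\emph{component} of $\pi$, or of a unit multiple of $\pi$, we mean a
prime ideal of $R$ minimal over $\pi$. Note that $\pa_s\pi$ and
$\pa_{s'}\pi$ are units of $R$.

\begin{lemma}\label{alg}
{\rm(a)} The ring $R/(\pi)$ is reduced. If $f\in F$ and $f(s)-f(s')$
lies in every component of $\pi$, then $f\in\kk(\zeta)$.

{\rm(b)} For each component $\p$, the ring $R_\p$ is a discrete
valuation ring with uniformizer $\pi$.
\end{lemma}

\begin{proof}
We have $R/(\pi)=F\otimes_{\kk(\zeta)}F$, which is reduced in
characteristic zero. If $f\otimes1=1\otimes f$ in this ring, then $1$
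and $f$ are dependent over $\kk(\zeta)$. This proves (a), and shows that
$\pi$ generates the maximal ideal of $R_\p$. Let
$f=\sum f_i(s)g_i(s')\ne0$, with the $f_i$ independent over $\kk$ and
$g_1\neq0$. The Wronskian of the $f_i$ is nonzero, so the unit $g_1(s')$
is an $R$-linear combination of $s$-derivatives of $f$. Hence $f$ is not
divisible in $R_\p$ by all powers of $\pi$.
\end{proof}

To a component $\p$ we attach the two-dimensional regular local ring
$\cO=R_\p[[\tau]]$, its maximal ideal $\m=(\pi,\tau)$, and its residue
field $\K=\K_\p$. The vector fields preserving $\m$ induce a
$2n$-dimensional space $\cT$ of derivations of $\K$. For a derivation
$D$ of $\kk$, acting on $F$ coefficientwise, put
\begin{equation}\label{hat}
\hat D=D-(D\zeta/\dot\zeta)\,\pa_s,\qquad
\pa_\zeta=\dot\zeta^{-1}\pa_s .
\end{equation}
These derivations preserve $\kk(\zeta)$. When they act on both factors
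and $D$ runs over the coordinate derivations of $\kk$, they form a basis
of $\cT$.

Components will arise from scalar Jacobi equations. Let $q\in\kk[[s]]$,
and let $j$ solve $\ddot j+qj=0$ with $j=0$, $\dot j=1$ at $s=s'$. If
$h$ and $zh$ are solutions with Wronskian $h^2\dot z=1$, then
\begin{equation}\label{jz}
j=h(s)h(s')\bigl(z(s)-z(s')\bigr),\qquad \{z,s\}=2q,
\end{equation}
where $\{z,s\}$ is the Schwarzian derivative. With $C=-\pa_{s'}j$, we
have
\begin{equation}\label{C}
C\,\dot j\equiv1,\qquad C^2\equiv\dot z(s')/\dot z(s)\pmod j .
\end{equation}

Both a finite expansion and Huygens' principle imply that
\begin{equation}\tag{H}
w_p\equiv0\pmod\tau\quad\text{for some } p .
\end{equation}
In the second case, this is because the Taylor coefficients of $w_p$ in
$y,s,s'$ are polynomials in $u$ that vanish on the real null cone. The
next lemma says that folds are then impossible.

\begin{lemma}\label{fold}
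{\rm(a)} Suppose the expansion is finite. Let $\mathfrak q\subset\cO$ be
a prime of height one that contains $\delta$ but not $r\dot\delta$. If
$J\eta\equiv0$ modulo $\mathfrak q$, then
$\pa_\eta\delta\in\mathfrak q$.

{\rm(b)} Suppose {\rm(H)} holds, and $\m$ contains $\delta$ but not
$r\dot\delta$. If $J\eta\equiv0$ modulo $\m$, then
$\pa_\eta\delta\in\m$.
\end{lemma}

\begin{proof}
Put $Q=\sum_i(\delta X_i\delta)^2\in\cR$. In the residue field of
$\mathfrak q$ or $\m$ we have $\dot\delta\ne0$, so $J$ has corank one.
We may take $\eta\neq0$ and write $\adj J=\eta\theta^T$, where $\theta$
spans $\ker J^T$. By \eqref{gauss}, $\dot J\eta$ is a multiple of
$\theta$. Since $\dot\delta=(\theta,\dot J\eta)$, we get
$|\theta|^2\ne0$. Now $Q=|\theta|^2(\pa_\eta\delta)^2$ in this field, so
it suffices to show that $Q$ vanishes there.

We work in $\cO_{\mathfrak q}$, where $\delta$ is a uniformizer; in case
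(b) we take $\mathfrak q=(\delta)$. For regular $f$,
\[
-\cL[f\delta^{-l}]=l(l+2)\,Qf\,\delta^{-l-4}+O(\delta^{-l-3}).
\]
On the other hand, $r\pa_s+\nu$ raises the order of a pole by exactly
one. Since $U_0=r^{n/2}\delta^{-1/2}\Pi$, induction in \eqref{tr} gives
\[
\delta^{3\nu}w_\nu\equiv c_\nu\Bigl(\frac{Q}{r\dot\delta}\Bigr)^{\nu}
\pmod\delta,\qquad
c_0=1,\quad c_{\nu+1}=-\frac{(6\nu+1)(6\nu+5)}{12(\nu+1)}\,c_\nu .
\]
No $c_\nu$ is zero, which proves (a). In case (b), Lemma~\ref{sep} shows
that $\delta^{3p}w_p$ has entries in $\cO$, and by (H) they are
divisible by $\tau$. Hence $Q\in\m$.
\end{proof}

We now turn to products. When dealing with them, we use a frame adapted
to the product and replace $\kk$ by its algebraic closure.

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $K$ be the curvature of $\Sigma$ and $\lambda=|u_\Sigma|$. Then
$\delta=r\,j\,\delta_N$, where $j$ solves the Jacobi equation with
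$q=\lambda^2K(x)$ and $\delta_N$ is the Jacobi determinant of $N$. Write
$\mathsf T=T+T_N$ for the splitting of the spray. Let $Y$ be the
rotation of $v'_\Sigma$ at fixed $\xi,s,s'$, and $Y^\sharp$ the rotation
of $v_\Sigma$ at fixed $x,s,s'$. These four fields kill $r$ and $\tau$,
so they act on $R$. We have $Tj=\dot j-C$ and $[Y,[Y,T]]=-T$.

First we show that $C^2=1$ in $\K_\p$ for every component $\p$ of $j$.
Suppose that $f=r\delta_N$ lies in $\p$. Since $T_Nj=0$, the field $T_N$
does not lower the order of $f$ in $R_\p$. But
$T_Nf=(\pa_s+\pa_{s'})f$. Hence $(\pa_s+\pa_{s'})j=\dot j-C$ lies in
$\p$, and $C^2=1$ by \eqref{C}.

Suppose instead that $f\notin\p$. Then $Yj\in\p$ by
Lemma~\ref{fold}(b). For a field $D$ commuting with $\pa_s$, the field
$\tilde D=D-(Dj/\dot j)\pa_s$ kills $j$ and so acts on $\K$. The map
$D\mapsto\tilde D$ preserves brackets. On $\K$ we have $\tilde Y=Y$,
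$\tilde Yr=0$ and $\tilde Tr=C^2-1$. Applying
$[\tilde Y,[\tilde Y,\tilde T]]=-\tilde T$ to $r$, we find
$Y^2(C^2)=1-C^2$. Comparison of Jacobi fields gives $Y^\sharp\equiv CY$
modulo $j$. So we may exchange the two endpoints, and we get
$(CY)^2(C^{-2})=1-C^{-2}$. The two identities read
\[
2(YC)^2+2C\,Y^2C=1-C^2,\qquad 4(YC)^2-2C\,Y^2C=C^2-1 .
\]
Their sum gives $YC=0$, and then $C^2=1$.

By \eqref{C} and Lemma~\ref{alg}(a), it follows that $ds=\sigma\,dz$
with $\sigma\in\kk(z)$. We claim that the form $\sigma\,dz$ has no zeros
on the projective line. If it has one, we change the basis $h,zh$ so
that $\sigma$ vanishes at $z=0$, say to order $k-1\ge1$. Then
\[
K=-\{s,z\}/2\lambda^2\sigma^2\in\kk(z)
\]
has a pole of order $2k$ at $z=0$, because
$\{s,z\}\sim(1-k^2)/2z^2$. Therefore $\dot K$ has a pole of order $3k$.

Use \eqref{hat} with $\zeta=z$. The derivation $\hat D$ acts on $\kk(z)$
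through the coefficients, so it does not lower the order at $z=0$. It
commutes with $\pa_z$, the map $D\mapsto\hat D$ preserves brackets, and
$D=\hat D-(\hat Ds)\pa_s$. The identity $TK=\dot K$ becomes
$(1+\hat Ts)\dot K=\hat TK$. Thus $\hat Ts$ is a rational function of
$z$ with value $-1$ at $z=0$.

Let $Y_0$ be the rotation of $u_\Sigma$, and $H_0=[Y_0,T]$. The field
$Y^\sharp$ is a combination of $Y_0$ and $H_0$ whose coefficients are
two independent solutions of the Jacobi equation. Hence
$Y^\sharp=h\,(D_1-zD_2)$ for some basis $D_1,D_2$ of
$\kk Y_0+\kk H_0$. As $K$ depends only on $x$, we have $Y^\sharp K=0$,
that is,
\[
\hat D_1s-z\hat D_2s=(\hat D_1K-z\hat D_2K)/\dot K=O(z^k).
\]
The $z$-derivative of the left side is
$\hat D_1\sigma-z\hat D_2\sigma-\hat D_2s$. So $\hat D_2s$, and then
$\hat D_1s$, is a rational function vanishing at $z=0$. The same is
therefore true of $\hat Y_0s$, of $\hat H_0s$, and of
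$\hat Ts=-[\hat Y_0,\hat H_0]s$. This contradiction proves the claim.

Consequently $\dot z$ is a polynomial in $z$ of degree at most two, and
$\{z,s\}$ does not depend on $s$. So $\dot K=0$. At $s=0$ this says that
the linear form $dK(u_\Sigma)$ is divisible by $\tau$. Hence $dK=0$ at
the chosen point, which was arbitrary.
\end{proof}

Next, let $M=N_1\times N_2$, where $N_i$ has constant curvature
$\kappa_i$ and dimension at least two. Put $\lambda_i=|u_{N_i}|$ and
$S_i=S_{\kappa_i}(\lambda_ir)$. In $R$, the element $S_i$ is a unit
multiple of $\zeta_i(s)-\zeta_i(s')$, where
$\zeta_i=\exp(2\sqrt{-\kappa_i}\,\lambda_is)$ if $\kappa_i\ne0$ and
$\zeta_i=s$ otherwise. Let $\Lambda$ be the spherical Laplacian acting
on the direction of $v'_{N_1}$. It is a sum of squares of rotation
fields.

\begin{lemma}\label{odd}
Suppose that $\kappa_1\ne0$, that $\dim N_1=m+1$, and that {\rm(H)}
holds. Then no component of $S_1$ contains $r$. If a component of $S_1$
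does not contain $S_2$, it contains the entries of
\begin{equation}\label{prod}
\prod_{\nu=0}^{p-1}
\Bigl(\Lambda+\bigl(\nu+\tfrac m2\bigr)\bigl(\nu+1-\tfrac m2\bigr)\Bigr)
\,\Pi .
\end{equation}
\end{lemma}

\begin{proof}
Since $s$ is transcendental over $\kk(\zeta_1)$, the tensor square of
$\kk(\zeta_1,s)$ over $\kk(\zeta_1)$ is a domain in which $r\ne0$. The
ring $R/(S_1)$ is free over this domain, so $r$ is not a zero divisor in
it. This proves the first assertion.

At a component not containing $S_2$, the function $\Theta$ is $S_1^m$
times a rotation invariant unit. Write $\varrho=\lambda_1r$, $S=S_1$ and
$S'=\pa_\varrho S$, so that $S'^2\equiv1$ modulo $S$. We have
\[
-\cL=\pa_\varrho^2+m(S'/S)\,\pa_\varrho+S^{-2}\Lambda+\dots,
\]
where the omitted terms raise the order of a pole by at most one.
Induction in \eqref{tr} gives
$\Pi w_\nu=f_\nu\,(S'/\varrho S)^\nu+O(S^{1-\nu})$, with $f_0=\Pi$ and
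\[
-(\nu+1)f_{\nu+1}=
\bigl(\Lambda+(\nu+\tfrac m2)(\nu+1-\tfrac m2)\bigr)f_\nu .
\]
As in Lemma~\ref{fold}(b), condition (H) forces $f_p\equiv0$ modulo
$\m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}(a)]
Let $\cL$ have a finite expansion on a surface $\Sigma$. The operator
$\cL-\Delta_{\R^2}$ on $\Sigma\times\R^2$ has the same Hadamard
coefficients, so $\Sigma$ has constant curvature by Theorem~\ref{T2}.
Suppose this curvature is not zero, and apply Lemma~\ref{odd} with
$N_1=\Sigma$, $m=1$ and $S_2=\lambda_2r$. The entries of \eqref{prod}
lie in every component of $S_1$, so they are divisible by $S_1$ and
vanish at $s=s'$. But restriction to $s=s'$ commutes with $\Lambda$ and
turns $\Pi$ into $1$. We obtain $\prod(\nu+\frac12)^2=0$, which is
false.
\end{proof}

We come to part (b). Until its proof is complete, $g$ is Riemannian,
$n=3$, and $\cL$ is a Schr\"odinger operator with a finite expansion.
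The field $\kk$ is again the fraction field of $\cA/(\tau)$. Complex
conjugation of coefficients acts on $\kk$, $F$ and $R$, fixing
$y,u,s,s'$.

Modulo $\tau$, the matrix $J$ maps the flag
$\langle v'\rangle\subset v'^\perp$ to
$\langle v\rangle\subset v^\perp$. The curvature operator acts on
$v^\perp/\langle v\rangle$ as multiplication by $\Ric(v,v)$. Hence,
after parallel transport, $J$ acts on the three successive quotients by
$r,j,r$, where $j$ is given by \eqref{jz} with $q=\Ric(v,v)$. In
particular,
\[
\delta\equiv r^2j\pmod\tau .
\]
We choose $z$ fixed by conjugation. Our aim is to show that $r$ and $j$
have the same components. A component of only one of them will produce a
field of isotropic lines, and the following lemma will rule this out.

Let $\p,\p'$ be components of $\zeta(s)-\zeta(s')$. Form
$\K_\p\otimes_F\K_{\p'}$ using the first factor $F$ of each. This ring
is a localization of the threefold tensor product of $F$ over
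$\kk(\zeta)$, and it is reduced. We call its residue fields at minimal
primes \emph{triples}. A triple contains three copies $(x_i,v_i,s_i)$ of
$(x,v,s)$. By flatness, each pair of copies defines a component
$\p_{ik}$, and $\p_{12}=\p$, $\p_{13}=\p'$. The derivations \eqref{hat}
act on each triple.

\begin{lemma}\label{real}
Let $\zeta$ be $s$ or $z$, and let $\cC$ be a set of components of
$\zeta(s)-\zeta(s')$ stable under conjugation. Suppose that isotropic
lines $\ell_\p\subset\K_\p^3$ are given for $\p\in\cC$, compatibly with
conjugation, and that

{\rm(i)} $\ell_\p$ is preserved by all $D\in\cT$ with $dx(D)=0$;

{\rm(ii)} $\ell_\p=\ell_{\p'}$ in every triple formed from
$\p,\p'\in\cC$.

\noindent Then $\cC$ is empty.
\end{lemma}

\begin{proof}
Suppose not. By (ii), corresponding affine coordinates of $\ell_\p$ and
$\ell_{\p'}$ satisfy $f\otimes1=1\otimes f'$ in the reduced ring
$\K_\p\otimes_F\K_{\p'}$. Hence $f=f'\in F$. So all the $\ell_\p$ come
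from one line in $F^3$, and this line is fixed by conjugation. Span it
by a vector $f$ with one coordinate equal to $1$.

The field $\pa_s-\mathsf T$ and the rotations of $v$ fix $x$ and $\tau$.
They define elements of $\cT$ after we add multiples of $\pa_{s'}$, so
by (i) they kill $f$. The equation $\dot f=\mathsf Tf$ shows that $f$
has no pole at $s=0$. The coordinates of $f(0)$ are killed by the
rotations of $u$, which span the tangent plane of the cone $\tau=0$. So
they lie in the fraction field of $\C[[y]]$. Being fixed by conjugation,
they lie in that of $\R[[y]]$. This field is formally real, which
contradicts $|f(0)|^2=0$.
\end{proof}

In the next two proofs we use the following observation. If a derivation
$D_0$ satisfies $dx(D_0)=d\xi(D_0)=0$, then for any other $D$,
\begin{equation}\label{lie}
D_0\bigl(dx(D)\bigr)=dx([D_0,D]),\qquad
D_0\bigl(d\xi(D)\bigr)=d\xi([D_0,D]).
\end{equation}

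\begin{lemma}\label{jr}
Every component of $j$ contains $r$.
\end{lemma}

\begin{proof}
Let $\cC$ be the set of components of $j$ not containing $r$, and let
$\p\in\cC$. Then $\m=(\delta,\tau)$, and $\dot\delta=r^2\dot j\ne0$ in
$\K$. Write $\adj J\equiv\eta\theta^T$ modulo $\delta$, and put
$Y=\pa_\eta$. Lemma~\ref{fold}(a) gives $Y\delta\in(\delta)$, and
\eqref{gauss} gives $Y\tau=2(\eta,v')\in(\delta)$. So $Y$ acts on $\K$.
In $\K^3$ the vector $\eta$ lies in $v'^\perp$. It is not parallel to
$v'$, because $Jv'=rv\ne0$. Therefore
\begin{equation}\label{Yv}
Yv'=\eta,\qquad Yv=\dot J\eta,\qquad
|Yv|^2=\dot j^2|\eta|^2\ne0 .
\end{equation}

\emph{Step 1: the two endpoints are related conformally.} The maps
$dx,d\xi:\cT\to\K^3$ are onto, since a field tangent to $\tau=0$ can be
made tangent to $j=0$ by adding a multiple of $\pa_{s'}$, or of $\pa_s$.
Both kill the three-dimensional span $\cT_0$ of $Y,\cE_0,\cE_1$, which
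is thus their common kernel. Call an element \emph{constant} if $\cT_0$
kills it. We have $dx=A\,d\xi$ for an invertible matrix $A$, which is
constant by \eqref{lie}. By \eqref{var}, $v'=A^Tv$.

Since $Yv$ and $\cE_1v=v$ are independent, $v$ is a generic point of the
isotropic cone over the field of constants. So $|A^Tv|^2=0$ implies that
$AA^T$ is a constant scalar. By \eqref{Yv} and $\eta=A^TYv$, this scalar
is $\dot j^{-2}$. In particular, $Y\dot\delta=0$ in $\K$.

\emph{Step 2: there is a constant vector $a$ with $1/r=(v,a)$.} Filter
$\cO[1/\delta]$ by powers of $\delta$. Since
$\delta X_i\equiv\theta_iY$, each $X_i$ lowers the order by at most one
and sends $\tau$ into $\cO$. It therefore induces a derivation
$\bar X_i$ of degree $-1$ on the associated graded ring modulo $\tau$,
which is $\K[\delta^{\pm1}]$. On $\K$ it acts as
$\theta_i\delta^{-1}Y$. We have
\[
[\bar X_i,\bar X_k]=0,\qquad \bar X_iv_k=\bar X_kv_i,\qquad
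\sum v_i\bar X_i=\dot\delta\,\pa_\delta .
\]
The first identity holds because $[X_i,X_k]$ is a regular combination of
the $X_l$. The second holds because $2rv$ is the gradient of $\gamma$,
and the third because $\sum v_iX_i=\pa_s+\cE_1/r$.

The $\bar X_i$ thus span the same plane as $\delta^{-1}Y$ and
$\pa_\delta$. So there is a relation $\sum a_i\bar X_i=0$ over $\K$,
unique up to a factor. Normalize one coordinate of $a$ to be $1$.
Commuting the relation with $\bar X_k$, $\cE_0$ and $\cE_1$ shows that
$a$ is constant. Also $\bar X_k(v,a)=\sum a_i\bar X_iv_k=0$, so $r(v,a)$
is constant. If it were zero, $a$ would be orthogonal to $v$ and $Yv$,
hence parallel to $v$. Then $Yv$ would be parallel to $v$, contrary to
\eqref{Yv}. So we can rescale $a$ to make $r(v,a)=1$. As $v$ is generic,
this equation determines the constant vector $a$ uniquely.

\emph{Step 3: $a$ is isotropic.} Put $t=(\delta/\dot\delta)\,v$, so that
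$\sum t_i\bar X_i=\delta\pa_\delta$. From
$[\bar X_k,\delta\pa_\delta]=\bar X_k$ we see that $\bar X_kt-e_k$ is
parallel to $a$. Suppose $|a|^2\ne0$, and let $t^\perp$ be the
orthogonal projection of $t$ to the plane $a^\perp$. On functions of
$t^\perp$, the operator $\sum\bar X_k^2$ is then the Laplacian of this
plane. Since $|t|^2=0$,
\[
|t^\perp|^2=-(t,a)^2/|a|^2=\delta^2/c,\qquad
c=-r^2\dot\delta^2|a|^2 ,
\]
and $Yc=0$ by Step 1. Hence
$\sum\bar X_k^2\,\delta^{-l}=l^2c\,\delta^{-l-2}$. As
$U_0=r^{3/2}\delta^{-1/2}$, induction in \eqref{tr} shows that
$\delta^\nu w_\nu$ has entries in $\cO$. Its residue is a scalar
$c_\nu\in\K$, killed by $Y$, with $c_0=1$ and
\[
-(\nu+1)\,r\dot\delta\,c_{\nu+1}=(\nu+\tfrac12)^2\,c\,c_\nu .
\]
So no $w_\nu$ vanishes, a contradiction.

\emph{Step 4.} The isotropic lines $\ell_\p=\langle a\rangle$ are
compatible with conjugation and satisfy condition (i) of
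Lemma~\ref{real}. It remains to check (ii). In a triple, Step 1 shows
that $dx_1,dx_2,dx_3$ have the same kernel, so the three notions of
constant agree. If $s_2=s_3$, then $(v_1,a_{12})=(v_1,a_{13})$, whence
$a_{12}=a_{13}$. Otherwise $\p_{23}\in\cC$, and the identity
$s_1-s_3=(s_1-s_2)+(s_2-s_3)$ becomes
\[
\frac1{(v_1,a_{13})}=\frac1{(v_1,a_{12})}
+\frac1{(v_1,A_{12}\,a_{23})} .
\]
This is an identity of rational functions on the isotropic cone. The
three constant vectors in it are isotropic, so each term has a pole
along exactly one line of the cone. The three lines must therefore
coincide. By Lemma~\ref{real}, $\cC$ is empty.
\end{proof}

\begin{lemma}\label{rj}
Every component of $r$ contains $j$.
\end{lemma}

\begin{proof}
Let $\p$ be any component of $r$, so that $\m=(r,\tau)$. By
\eqref{gauss}, $\delta=r\delta_1$, where $\delta_1$ is, up to a unit,
the determinant of the map $J:v'^\perp\to v^\perp$ between free
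$\cO$-modules of rank two. We have $\delta_1\equiv rj$ modulo $\tau$.

\emph{Step 1: $J$ has rank at most one over $\K$; and if $j\notin\p$,
then $(\delta_1)=(r)$.} Suppose first that $J$ has rank two over $\K$.
Then modulo $r$ it induces an isomorphism
$\cO^3/\langle v'\rangle\to v^\perp$. The natural map
$v'^\perp\to\cO^3/\langle v'\rangle$ has determinant $\tau$ times a
unit. So $\delta_1$ is congruent to a unit multiple of $\tau$ modulo
$r$.

It follows that if either assertion fails, then $\delta_1\notin\m^2$ and
$(\delta_1)\ne(r)$, and over $\K$ the kernel of $J$ on $v'^\perp$ is
$\langle v'\rangle$. Thus $\cO/(\delta_1)$ is a discrete valuation ring,
and there is a vector $\eta\in v'^\perp$ with $J\eta\equiv0$ modulo
$\delta_1$ and $\eta\equiv v'$ modulo $\m$. Also
$\dot\delta_1\notin(\delta_1)$, because $\pa_s$ lowers the order of $rj$
in $R_\p$.

By Lemma~\ref{fold}(a), the field $Y=\pa_\eta$ acts on
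$\cO/(\delta_1)$. So does $\cE_1$. In this ring $r$ and $\tau$ have
finite positive orders $k$ and $l$, so $f=\tau^k/r^l$ is a unit. Since
$Yr=Y\tau=0$, we have $(\cE_1-Y)f=(2k+l)f$. But the coefficients of
$\cE_1-Y$ lie in $\m$. This contradiction completes Step 1.

Now let $\cC$ be the set of components of $r$ not containing $j$, and
let $\p\in\cC$. In Steps 2 and 3 we work over $\cO/(r)=\K[[\tau]]$ and
its fraction field, adjoining square roots to $\K$ where necessary.
There $J$ kills $v'$, and by Step 1 it also kills a nonzero vector of
$v'^\perp$. Since $\tau\ne0$, it has rank one. Since $j\notin\p$, the
images of $J$ and $J^T$ are not isotropic, even modulo $\tau$. So
\[
J=\mu\,a\,a'^T,\qquad |a|^2=|a'|^2=1,
\]
where $\mu$ is a unit. Put $P=a^\perp$ and $P'=a'^\perp$; then $v\in P$
and $v'\in P'$.

\emph{Step 2: the leading terms of $\cL$ and $U_0$.} The fields tangent
to $r=0$ form a space of dimension seven, on which $dx$ and $d\xi$ are
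each onto. Their common kernel $\cT_0$ is spanned by $\cE_0$ and the
$\pa_\eta$ with $\eta\in P'$. As before, call an element constant if
$\cT_0$ kills it. The pairs $(\omega,\omega')$ satisfying
$(\omega,dx)=(\omega',d\xi)$ form a plane, which is the graph of an
isomorphism $B:P'\to P$. By \eqref{lie} this plane is stable under
$\cT_0$, so it has a constant basis. Hence $B$, $a$ and $a'$ are
constant.

By \eqref{var}, $v=Bv'$. Since $|v|^2=|v'|^2$ and $v'$ is a generic
point of $P'$ over the constants, $B$ is an isometry. For $\eta\in P'$
we have $\dot J\eta=\pa_\eta v=B\eta$. Taylor's formula in $s$ now shows
that $\delta/r^2$ and $rJ^{-1}$ are regular, and that modulo $r$
\[
\delta/r^2=\pm\mu,\qquad rJ^{-1}=B^{-1}\ \text{on }P,\qquad
rJ^{-1}a=0 .
\]
So, to leading order in $r$, the operator $-\cL$ is $r^{-2}$ times the
Laplacian in the variable $v\in P$, and $U_0^2=\pm r/\mu$.

Let $W$ be the field that fixes $x,s,s'$ and satisfies $Wv=-a/\mu$. Then
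$d\xi(W)=a'$ is constant, so $[W,\cT_0]\subset\cT_0$ by \eqref{lie}.
Hence $b=Wa$ is a constant vector, and it lies in $P$. Applying $W$ to
$(v,a)=0$ gives
\[
1/\mu=(v,b).
\]

\emph{Step 3: $b$ is isotropic.} The Laplacian of $P$ sends $(v,b)^l$ to
$l(l-1)|b|^2(v,b)^{l-2}$. The operator $r\pa_s+\nu$ multiplies the
leading coefficient of a pole of order $k$ by $\nu-k$, which is nonzero
for $k\ge2\nu>0$. Induction in \eqref{tr} therefore gives
\[
r^{2\nu}w_\nu\equiv c_\nu\,\frac{|b|^{2\nu}}{(v,b)^{2\nu}}\pmod r,
\qquad c_0=1,\quad
c_{\nu+1}=-\frac{4\nu^2-\frac14}{\nu+1}\,c_\nu .
\]
Since the expansion is finite, $|b|^2=0$. It follows that $(Wb,b)=0$ and
$(Wb,a)=-|b|^2=0$, so $Wb$ is parallel to $b$. The fields tangent to
$r=0$ that fix $x$ are spanned by $W$ and $\cT_0$. All of them thus
preserve the line $\langle b\rangle$.

\emph{Step 4.} The vector $b$ is regular at $\tau=0$, and $(v,b)$ is a
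unit. So modulo $\tau$ it spans the isotropic line of $\ker J^T$
different from $\langle v\rangle$. Call this line $\ell_\p$. It is
defined over $\K$, is compatible with conjugation, and satisfies
condition (i) of Lemma~\ref{real}.

To check (ii), let $Z_1,Z_2,Z_3$ be the three copies of the matrix $Z$
of \eqref{Z} in a triple. The symmetric matrices $Z_1-Z_2$ and $Z_1-Z_3$
have rank one. Their difference has rank at most one, by Step 1 applied
to $\p_{23}$. So they are proportional, and \eqref{Z} gives
$\ker J_{12}^T=\ker J_{13}^T$. This proves (ii), and $\cC$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}(b)]
By Lemmas \ref{jr}, \ref{rj} and \ref{alg}(a), we have $s\in\kk(z)$ and
$z\in\kk(s)$. So $z$ is a fractional linear function of $s$, and
$\Ric(v,v)=\frac12\{z,s\}=0$ in $F$. At $s=0$ this says that $\Ric(u,u)$
is divisible by $|u|^2$. Thus $\Ric$ is proportional to $g$ at every
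point. In dimension three, this means that the curvature is constant.
\end{proof}

We close by returning to hyperbolic equations. A spherically symmetric
space-time is, locally and away from the centers of symmetry, a warped
product of a surface and a round sphere. The following statement
includes this case.

\begin{theorem}\label{T3}
Let $g=g_\Sigma+f^2g_N$ be a Lorentzian metric of even dimension
$n\ge4$, where $\Sigma$ is a surface, $f$ is a positive function on
$\Sigma$, and $N$ has constant curvature. There is a potential $V$ on
$\Sigma\times N$ for which $\Box_g+V$ satisfies Huygens' principle if
and only if $g$ is conformally flat.
\end{theorem}

\begin{proof}
Huygens' principle is preserved by conformal changes of the metric,
accompanied by the usual rescaling of the unknown function \cite{Gu}.
So is the form $\Box_g+V$. This proves the ``if'' part.

For the converse we may replace $g$ by the product metric
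$f^{-2}g_\Sigma+g_N$. By Theorem~\ref{T2} both factors have constant
curvature, and both have even dimension. If both are flat, we are done.
Otherwise, number them so that $\kappa_1\ne0$. In Lemma~\ref{odd} we
have $\Pi=1$ and $m$ odd, so \eqref{prod} is a nonzero number. Hence
every component of $S_1$ contains $S_2$, and $\zeta_2\in\kk(\zeta_1)$ by
Lemma~\ref{alg}(a). Since $s\notin\kk(\zeta_1)$, this forces
$\kappa_2\ne0$. By symmetry, $\kk(\zeta_1)=\kk(\zeta_2)$.

The Schwarzian derivatives $\{\zeta_i,s\}=2\kappa_i\lambda_i^2$ are
therefore equal. As $\lambda_1^2+\lambda_2^2=0$ in $\kk$, we get
$\kappa_1=-\kappa_2$. A product of two spaces of opposite constant
curvatures is conformally flat.
\end{proof}

For $n=4$, results of this kind are known from expansions at the
diagonal (see \cite{Gu,BSW}). Theorem~\ref{T3} shows, for example, that
in no dimension can a potential remove the tails of waves on any open
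part of a Schwarzschild--Tangherlini black hole.

\end{document}
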